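\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem,microtype}
\usepackage{cite}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Ext}{Ext}

\title[Complex threefolds with prescribed topology]
{Complex threefolds with prescribed fundamental group and integral homology}
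\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every closed oriented six-manifold $M$, we construct a compact
complex threefold with the fundamental group and the integral homology
groups of $M\#\PP^3$. In particular, every finitely presented group
$G$ with $H_1(G)=H_2(G)=0$ is the fundamental group of a complex
threefold with the homology of $\PP^3$. We deduce a complex analogue
of Kervaire's theorem on homology spheres: these groups are exactly the
fundamental groups of compact complex manifolds with the homology of
$S^3\times S^7$. The threefolds are obtained from a blow-up of $\PP^3$
by gluing lines to twisted cubics and then performing Hopf
transformations along elliptic curves in prescribed classes.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{intro:section}

How much of the topology of a closed manifold does a complex structure
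control? For complex surfaces, the classification imposes strong
restrictions on the fundamental group and on its relation to homology.
In higher dimensions, Yau's problem~\cite[Problem~52]{Yau} predicts
that there are no restrictions beyond the existence of an almost
complex structure.

The evidence in complex dimension three is of two kinds. On one side
are threefolds with very little homology. Claude and
Alp\"oge~\cite{AlpogeClaude} constructed a complex structure on $S^6$;
see also Engel~\cite{Engel}. Wang~\cite{Wang} then constructed a simply
connected complex rational homology sphere with $H_2=H_3=\Z/2$.
Related constructions give $S^2\times S^4$~\cite{GFL}, threefolds with
fundamental groups $\Z/2$ and $\Z/3$~\cite{Yang}, and all connected
sums of copies of $S^3\times S^3$~\cite{Viaclovsky}. The fundamental
groups available to these methods are very special.

On the other side is the theorem of Taubes~\cite{Taubes} that every
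finitely presented group is the fundamental group of a compact complex
threefold. A second proof is due to Panov and Petrunin~\cite{PP}.
Both proofs use twistor spaces, and neither allows one to prescribe
the second Betti number. We show that the fundamental group and all
the homology groups can be prescribed together, at the cost of
blowing up one point.

\begin{theorem}\label{intro:main}
Let $M$ be a closed, connected, oriented smooth six-manifold. There is
a compact complex threefold $X$ such that
\[
 \pi_1(X)\simeq\pi_1(M),\qquad
 H_i(X;\Z)\simeq H_i(M\#\PP^3;\Z)\quad\text{for all }i.
\]
\end{theorem}

Kervaire~\cite{Kervaire} proved that the fundamental groups of
homology spheres of any dimension at least five are the finitely
presented groups with vanishing first and second homology. Our
construction gives two complex versions of his theorem.

\begin{theorem}\label{intro:kervaire}
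For a finitely presented group $G$, the following are equivalent.
\begin{enumerate}
\item $H_1(G;\Z)=H_2(G;\Z)=0$.
\item $G$ is the fundamental group of a compact complex threefold with
the integral homology groups of $\PP^3$, whose second homology is
generated by a rational curve.
\item $G$ is the fundamental group of a compact complex fivefold with
the integral homology groups of $S^3\times S^7$.
\end{enumerate}
\end{theorem}

These theorems are proved in Sections~\ref{hom:section}
and~\ref{ce:section}. Twistor spaces cannot give (ii) in general. The
base would have to be a homology four-sphere, and Hausmann and
Weinberger~\cite{HW} found groups satisfying (i) for which none exists.

Our results fall short of Yau's problem in two respects. We do not
prescribe the cup products or the diffeomorphism type of $X$. We also
cannot remove the summand $\PP^3$, since $X$ always contains a curve on
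which $c_1$ is nonzero. In particular, we do not decide which groups
occur for complex homology six-spheres.

The proof is a surgery argument carried out among complex manifolds.
A Hopf transformation replaces an elliptic curve with flat normal
bundle by a Hopf surface. It was introduced by Tsuji~\cite{Tsuji} and
established in this generality by
Viaclovsky~\cite[Theorem~4.2]{Viaclovsky}. It kills a loop on the curve
together with the homology class of the curve. The essential point is
that, in a threefold with enough lines, the loop and the class can be
chosen almost freely, and that the blow-up of a single rational curve
makes the normal bundles of all the chosen elliptic curves flat. We use
this operation twice. The first surgery imposes the relations of the
group. The second removes the unwanted second homology, using spare
generators of the fundamental group.

Two further ingredients have precedents. Gluing along neighborhoods of
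lines is due to Kato~\cite{Kato82,Kato85}. We glue lines to twisted
cubics, because gluing two homologous lines would create third homology.
The elliptic curves come from a Runge theorem in which poles are
replaced by lines. This idea goes back to Donaldson~\cite{Donaldson}
and Gournay~\cite{Gournay}; see also~\cite{DGX}. Our proof treats one
coordinate at a time, in a configuration like the tubes of lines of
Alarc\'on and Forstneri\v c~\cite{AF}.

Section~\ref{con:section} constructs the initial threefold and the
surgery. Section~\ref{main:section} states the precise result and
performs the first surgery. Section~\ref{sph:section} shows that a
second surgery is possible, and Section~\ref{hom:section} performs it
and computes the fundamental group and homology.
Section~\ref{ce:section} constructs the fivefolds.
Appendix~\ref{app:curves} proves the existence of the required curves,
and Appendix~\ref{app:hopf} treats the Hopf transformation.

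\section{Construction}\label{con:section}

Homology has integer coefficients, threefolds are compact and
connected, and curves are compact. For $r>0$, put
\[
 T_r=\{[\xi:\eta]\in\PP^3:\ \xi,\eta\in\CC^2,\ |\eta|<r|\xi|\}.
\]
These tubes are all biholomorphic, and they form a neighborhood basis
of the line $\{\eta=0\}$. A \emph{flat line} in a threefold $X$ is the
image of this line under an open holomorphic embedding $T_r\to X$.
Every line inside the tube is again a flat line, in the same homology
class. Hence the flat lines of a given class cover an open set.
Through each point $x$ of this set they form a two-dimensional family,
whose general member misses any given curve not containing $x$.

A \emph{marking} of $X$ consists of a nonempty connected open set $U$
and a class $\ell\in H_2(X)$ such that every point of $U$ lies on a flat
line of class $\ell$. The lines need not be contained in $U$. Note that
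$c_1(\ell)=4$, so $\ell$ has infinite order.

A continuous map from a compact Riemann surface to $X$ is
\emph{admissible} if its image meets $U$ and it is holomorphic near
the preimage of $X\setminus U$. Let $\cP\subset H_2(X)$ be the set of
classes of admissible maps from $\PP^1$, and let $\langle\cP\rangle$
be the subgroup it generates. Call $w\in\cP$ \emph{big} if, for every
$a\in\langle\cP\rangle$, we have $a+\mu w\in\cP$ for all large integers
$\mu$.

\begin{lemma}\label{con:big}
Suppose that $H_2(X)$ is free and has a direct summand $Q$ of rank at
least three with $\ell\in Q\subset\langle\cP\rangle$. Then there are a
big class $w$ and a class $\ell_0\in Q$ such that $\ell\in\Z\ell_0$
and $w,\ell_0$ are part of a basis of $H_2(X)$.
\end{lemma}

\begin{proof}
The set $\cP$ is closed under addition. Indeed, make each of two
admissible maps constant on a small disc mapped into $U$, and join the
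discs by a tube mapped to a path in $U$. Give the resulting sphere any
complex structure agreeing with the old ones outside the discs.

It follows that the sum $w_0$ of a finite subset of $\cP$ generating
$\langle\cP\rangle$ is big, and that the sum of a big class and an
element of $\cP$ is big. Thus, for each $q\in\langle\cP\rangle$, the
class $\mu w_0+q$ is big when $\mu$ is large.

Choose a primitive $\ell_0\in Q$ with $\ell\in\Z\ell_0$. A projection
onto $Q$ gives a map $\pr:H_2(X)\to Q/\Z\ell_0$, whose target is free
of rank at least two. Write $\pr(w_0)=dp$ with $p$ primitive and
$d\geq0$. Choose $q\in Q$ so that $p,\pr(q)$ are part of a basis. For
$w=\mu w_0+q$, the vector $\pr(w)=\mu dp+\pr(q)$ is primitive. Hence
$w,\ell_0$ are part of a basis of $H_2(X)$.
\end{proof}

\subsection{The initial threefold}

\begin{proposition}\label{con:initial}
For $n\geq1$ and $k\geq n+3$, there is a marked threefold
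$(X_0,U_0,\ell)$ with the following properties.
\begin{enumerate}
\item The group $\pi_1(X_0)$ is free of rank $n$, and
$\pi_1(U_0)\to\pi_1(X_0)$ is an isomorphism.
\item $H_2(X_0)\simeq\Z^{k+1-n}$ and $\chi(X_0)=4+2k-4n$.
\item For every curve $Y\subset X_0$, the group $H_2(X_0)$ is generated
by smooth rational curves which meet $U_0$ and miss $Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $V$ be the blow-up of $\PP^3$ at general points $p_1,\dots,p_k$.
Write $\ell$ for the class of a general line and $e_i$ for the class of
a line in the exceptional plane over $p_i$.

For $1\leq j\leq n$, take $p_1,p_2,p_3,p_{3+j}$ as coordinate points
and consider the Cremona involution $[x_i]\mapsto[x_i^{-1}]$. On the
blow-up of these four points, it is an automorphism of the complement
of the strict transforms of the six coordinate lines. It carries a
general line to the strict transform of a twisted cubic through the
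four points. We obtain a flat line $C_j\subset V$ of class
\[
 [C_j]=3\ell-e_1-e_2-e_3-e_{3+j}.
\]
Choose also general lines $L_1,\dots,L_n$. For general choices, the
$2n$ curves $L_j,C_j$ are pairwise disjoint; call them the centers.

Fix a general point $x_0$. Let $\Lambda_0$ be a general line through
$x_0$, and let $\Lambda_i$ be the strict transform of the line through
$x_0$ and $p_i$. These curves miss the centers. Choose embeddings
$\varphi_j,\psi_j:T_1\to V$ around $L_j,C_j$, whose images have closures
disjoint from each other and from all the $\Lambda_i$.

Join $x_0$ to the boundary of each of the $2n$ tubes of radius $1/2$
by an arc avoiding the exceptional planes and the interiors of these
tubes. Each point of the arcs lies on a line of $\PP^3$ missing the
$p_i$ and the centers. By compactness, there is $\epsilon<1/2$ such that
these lines can be chosen to miss the closed tubes of radius $\epsilon$.

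Remove the closed tubes of radius $\epsilon^2$. For each $j$, identify
the images under $\varphi_j$ and $\psi_j$ of the neck
$\{\epsilon^2|\xi|<|\eta|<|\xi|\}$ by
\[
 [\xi:\eta]\longmapsto[\eta:\epsilon^2\xi].
\]
This map sends $|\eta|/|\xi|=r$ to $\epsilon^2/r$. The result is a
compact complex threefold $X_0$. Topologically, it is obtained by
removing the open tubes of radius $\epsilon$ from $V$ and identifying
the $2n$ boundary components $S^2\times S^3$ in pairs.

Removing the tubes changes neither $\pi_1$ nor $H_2$, because the
centers have real codimension four. Thus $\pi_1(X_0)$ is free of rank
$n$, and Mayer--Vietoris gives
\[
 H_2(X_0)=H_2(V)\big/
 \langle\,2\ell-e_1-e_2-e_3-e_{3+j}:1\leq j\leq n\,\rangle .
\]
The relations eliminate $e_4,\dots,e_{n+3}$. Also
$\chi(X_0)=\chi(V)-2n\chi(S^2)$, which proves (ii).

Every point of a neck lies on a line $\eta=\alpha\xi$ in that neck,
with $\alpha$ a multiple of a unitary matrix. Such a line has class
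$\ell$. Closing up the arcs through the necks, we obtain free generators
of $\pi_1(X_0)$ inside the open set covered by flat lines of class
$\ell$. Perturb them to an embedded wedge of circles at $x_0$, and let
$U_0$ be a thin regular neighborhood. This proves (i).

The curves $\Lambda_i$ have classes $\ell,\ell-e_1,\dots,\ell-e_k$ and
meet $U_0$. Each moves in a family which foliates an open set, so it can
be moved off $Y$. This proves (iii).
\end{proof}

\subsection{Elliptic and rational curves}

For the rest of this section, $(X,U,\ell)$ is a marked threefold and
$x_0\in U$. The next two statements are proved in
Appendix~\ref{app:curves}.

\begin{proposition}\label{con:elliptic}
Let $a\in\cP$, let $\gamma$ be a loop in $U$ based at $x_0$, and let $B$
be a neighborhood of $x_0$. There is $N_0$ such that, for every
$N\geq N_0$ and every curve $Y\subset X$, there is a smooth elliptic
curve $E\subset X\setminus Y$ with the following properties.
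\begin{enumerate}
\item $[E]=a+N\ell$.
\item The normal bundle satisfies $H^1(E,N_E(-p))=0$ for all $p\in E$.
\item There is a smooth nonseparating simple closed curve
$\beta\subset E$ which lies in $U$, meets $B$, and is freely homotopic
to $\gamma$ in $U$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{con:rational}
The point $x_0$ has an open neighborhood $B\subset U$ with the following
property. Suppose we are given finitely many points of $B$, a tangent
line at each, and a curve $Y\subset X$. For arbitrarily large $N$, there
is a smooth rational curve of class $N\ell$ which passes through the
points with the given tangents and meets $Y$ nowhere else.
\end{lemma}

The curves of Proposition~\ref{con:elliptic} have normal bundles of
large degree. One blow-up corrects all of them.

\begin{proposition}\label{con:flat}
Let $B$ be as in Lemma~\ref{con:rational}. Let $E_1,\dots,E_r$ be
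disjoint elliptic curves, with loops $\beta_i$, as in
Proposition~\ref{con:elliptic}. There is a smooth rational curve $S$,
with $c_1([S])$ arbitrarily large, such that:
\begin{enumerate}
\item $S$ meets $E_i$ in exactly $c_1([E_i])>0$ points, all in
$B\setminus\beta_i$, and is nowhere tangent to $E_i$;
\item in the blow-up of $X$ along $S$, the normal bundle of the strict
transform of each $E_i$ is a sum of two line bundles of degree zero.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $E=E_i$, and put $d=\deg N_E=c_1([E])$. Given distinct points
$p_1,\dots,p_d\in E$ and lines $\nu_j\subset N_{E,p_j}$, let
$N'\subset N_E$ be the sheaf of sections whose value at each $p_j$ lies
in $\nu_j$. It has degree zero. If $S$ meets $E$ exactly at the $p_j$,
with tangents projecting onto the $\nu_j$, then $N'$ is the normal
bundle of the strict transform. To see this, write locally
$E=\{y=z=0\}$ and $S=\{x=z=0\}$. In the chart $z=xz'$ of the blow-up,
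the new normal frame is $\partial_y$, $\partial_{z'}=x\partial_z$.

The choices $(p_j,\nu_j)$ form an irreducible algebraic variety.
Consider the condition that $N'$ be semistable with two nonisomorphic
Jordan--H\"older factors. It is Zariski open, and it implies that $N'$
is the direct sum of these factors~\cite{Atiyah}.

We show that the condition holds for some choice. Let $L_1\not\simeq L_2$
be line bundles of degree zero. Every line bundle of degree $-1$ on
$E$ has the form $\cO(-p)$, so
$\mathcal Hom(L_1\oplus L_2,N_E)$ is globally generated by
Proposition~\ref{con:elliptic}(ii). Riemann--Roch also gives $d\geq2$.
A general homomorphism $L_1\oplus L_2\to N_E$ is transverse to the rank
strata. Its determinant therefore has $d$ simple zeros, and its image
is a sheaf of the form $N'$.

A nonempty Zariski open set is dense in the classical topology, so the
condition holds for a choice with all $p_j\in B\setminus\beta_i$.
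Make such a choice for every $i$ and apply Lemma~\ref{con:rational}
with $Y=\bigcup E_i$.
\end{proof}

\subsection{The Hopf transformation}

We use the following case of the construction of Tsuji~\cite{Tsuji}
and Viaclovsky~\cite[Theorem~4.2]{Viaclovsky}. Since we need the
additional statements (i) and (ii), a proof is included in
Appendix~\ref{app:hopf}.

\begin{proposition}\label{con:hopf}
Let $E$ be a smooth elliptic curve in a threefold $W$, whose normal
bundle is a sum of two line bundles of degree zero. Let $\beta\subset E$
be an oriented nonseparating simple closed curve. There is a threefold
$W'$ containing a Hopf surface $H\cong S^1\times S^3$, with
$W'\setminus H=W\setminus E$ as complex manifolds, such that:
\begin{enumerate}
\item there are holomorphic discs in $W'$ which meet $H$ once,
transversely, and whose oriented boundaries are arbitrarily close
to $\beta$ in $W$;
\item the normal circle bundle of $H$ over a generator of $H_1(H)$ is a
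torus homologous to $\pm E$ in $W$.
\end{enumerate}
\end{proposition}

\subsection{The surgery}

\begin{proposition}\label{con:surgery}
Let $\gamma_1,\dots,\gamma_r$ be loops in $U$ based at $x_0$, with
$r\geq2$. Let $K\subset\langle\cP\rangle$ be a subgroup generated by $r$
elements $w,a_2,\dots,a_r$, where $w$ is big and $\ell\in\Z a_2$. There is
a threefold $X'$ with
\[
 \pi_1(X')=\pi_1(X)/\langle\!\langle\gamma_1,\dots,\gamma_r
 \rangle\!\rangle,\qquad \chi(X')=\chi(X)+2,
\]
and an exact sequence
\begin{equation}\label{con:sequence}
 0\longrightarrow\bigl(H_2(X)/K\bigr)\oplus\Z f
 \longrightarrow H_2(X')\longrightarrow\Z^r
 \xrightarrow{\ ([\gamma_i])\ }H_1(X).
\end{equation}
The class $f$ satisfies $c_1(f)=1$ and is represented by infinitely many
pairwise disjoint smooth rational curves. The Chern number $c_1^3(X')$
can be made arbitrarily negative.
\end{proposition}

\begin{proof}
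Choose $\mu\geq1$ with $a_i+\mu w\in\cP$ for all $i\geq2$. For large $N$, put
\[
 v_1=w+N\ell,\qquad
 v_i=a_i+\mu v_1=(a_i+\mu w)+\mu N\ell\quad(i\geq2).
\]
These classes generate $K$, because $\ell\in\Z a_2$. Fix $B$ as in
Lemma~\ref{con:rational}. Proposition~\ref{con:elliptic} gives disjoint
elliptic curves $E_i$ of class $v_i$, with loops $\beta_i$ homotopic to
$\gamma_i$. Let $W$ be the blow-up of $X$ along the curve $S$ of
Proposition~\ref{con:flat}. Apply Proposition~\ref{con:hopf} to each
strict transform $\widetilde E_i$ and its loop $\beta_i$. This gives
$X'$, containing disjoint Hopf surfaces $H_i$. Put
\[
 W^\circ=W\setminus\bigcup\widetilde E_i=X'\setminus\bigcup H_i.
\]

We have $\pi_1(W^\circ)=\pi_1(W)=\pi_1(X)$, and the meridian of $H_i$ is
conjugate to $\gamma_i$. Van Kampen's theorem gives $\pi_1(X')$.
Elliptic curves and Hopf surfaces have Euler characteristic zero, so
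$\chi(X')=\chi(W)=\chi(X)+2$.

Let $f$ be the class of a fiber of the exceptional divisor over $S$.
Then $c_1(f)=1$, and all but finitely many fibers lie in $W^\circ$.
Moreover,
\[
 H_2(W^\circ)=H_2(W)=H_2(X)\oplus\Z f,\qquad
 [\widetilde E_i]=v_i-c_1(v_i)f.
\]
The Thom isomorphism identifies $H_j(X',W^\circ)$ with
$\bigoplus_iH_{j-2}(H_i)$. By Proposition~\ref{con:hopf}, the sequence of
the pair becomes
\[
 \Z^r\xrightarrow{\ (\pm[\widetilde E_i])\ }H_2(W)
 \longrightarrow H_2(X')\longrightarrow\Z^r
 \xrightarrow{\ ([\gamma_i])\ }H_1(X).
\]
The third arrow records the intersection numbers with the $H_i$. The
automorphism $a+jf\mapsto a+(c_1(a)+j)f$ of $H_2(W)$ fixes $f$ and sends
$[\widetilde E_i]$ to $v_i$. This gives \eqref{con:sequence}.

Since $c_1(W)$ vanishes on each $\widetilde E_i$, it comes from a class
$c\in H^2_c(W^\circ)$. On $X'$, the difference $c_1(X')-c$ vanishes on
$W^\circ$, so it is a combination of the classes dual to the $H_i$.
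These have zero product with $c$ and with each other. They also have
square zero, because $H^2(H_i)=0$. Therefore
\[
 c_1^3(X')=c^3=c_1^3(W)=c_1^3(X)-2c_1([S])-2,
\]
and $c_1([S])$ is arbitrarily large.
\end{proof}

\section{Main result}\label{main:section}

For a connected complex $M$ with fundamental group $G$, we have Hopf's
exact sequence
\begin{equation}\label{main:hopf}
 \pi_2(M)\longrightarrow H_2(M)\longrightarrow H_2(G)\longrightarrow0.
\end{equation}
If a threefold contains a rational curve of class $f$ with $c_1(f)=1$,
its second homology is therefore $A\oplus\Z f$, where $A=\ker c_1$
surjects onto $H_2(G)$. Its third Betti number is even, by Poincar\'e
duality. We prove that there are no further constraints on these data.

\begin{theorem}\label{main:theorem}
Let $G$ be a finitely presented group, let $A$ be a finitely generated
abelian group which surjects onto $H_2(G)$, and let $b\geq0$ be an
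integer. There is a compact complex threefold $X$ with
\begin{equation}\label{main:invariants}
 \pi_1(X)\simeq G,\qquad H_2(X)\simeq A\oplus\Z f,\qquad b_3(X)=2b.
\end{equation}
The class $f$ satisfies $c_1(f)=1$ and is represented by infinitely many
pairwise disjoint smooth rational curves. The Chern number $c_1^3(X)$
can be made arbitrarily negative.
\end{theorem}

Choose a presentation
$G=\langle x_1,\dots,x_g\mid\gamma_1,\dots,\gamma_s\rangle$, with
$s\geq2$, whose relators come in mutually inverse pairs. Write
$i\mapsto i^*$ for the pairing, so that $\gamma_{i^*}=\gamma_i^{-1}$.
For a large integer $m$, set
\begin{equation}\label{main:numbers}
 n=g+m,\qquad k=2n-2-b_1(G)+\rk A-b.
\end{equation}
Since $k-n$ tends to infinity with $m$, we may assume $k-n\geq s+1$.

Take $(X_0,U_0,\ell)$ from Proposition~\ref{con:initial}, and denote free
generators of $\pi_1(U_0)$ by $x_1,\dots,x_g,y_1,\dots,y_m$. By part (iii)
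of that proposition, $\langle\cP\rangle=H_2(X_0)$. Apply
Lemma~\ref{con:big} with $Q=H_2(X_0)$. Extend $w,\ell_0$ to a basis,
and let $K_0$ be the span of its first $s$ elements. Let $X_1$ be the
threefold obtained from Proposition~\ref{con:surgery}, applied to
$K_0$ and $\gamma_1,\dots,\gamma_s$.

\begin{lemma}\label{main:first}
We have $\pi_1(X_1)=G*\langle y_1,\dots,y_m\rangle$. The group $H_2(X_1)$
is free of rank $m+\rk A-b$. It contains
$Q_1=(H_2(X_0)/K_0)\oplus\Z f$ as a direct summand of rank at least three.
\end{lemma}

\begin{proof}
The first assertion is part of Proposition~\ref{con:surgery}. The group
$Q_1$ is free of rank $k+2-n-s\geq3$. The relators span a subgroup of
rank $g-b_1(G)$ in $H_1(X_0)$. By \eqref{con:sequence}, the quotient
$H_2(X_1)/Q_1$ is thus free of rank $s-g+b_1(G)$. Add the two ranks and
use \eqref{main:numbers}.
\end{proof}

\section{The spherical classes}\label{sph:section}

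The first surgery creates new classes in $H_2$, which cross the Hopf
surfaces. To remove them by a second surgery, we must express them in
terms of admissible spheres.

Let $S,E_i,\beta_i,H_i$ be the curves, loops, and surfaces used to
construct $X_1$, and put $Y=S\cup\bigcup E_i$. The open set
$X_0\setminus Y$ is contained in $X_1$. Every point of
$U_1=U_0\setminus Y$ lies on a flat line of class $\ell$ which misses
$Y$. Hence $(U_1,\ell)$ is a marking of $X_1$, and $\ell\in Q_1$. Let
$\cP_1$ be its set of classes of admissible spheres. Since curves have
real codimension four, inclusion gives isomorphisms
\begin{equation}\label{sph:groups}
 \pi_1(U_1)\simeq\pi_1\Bigl(X_1\setminus\bigcup H_i\Bigr)
 \simeq\pi_1(X_0).
\end{equation}

\begin{proposition}\label{sph:generate}
The group $\langle\cP_1\rangle$ is the image of
$\pi_2(X_1)\to H_2(X_1)$, and it contains $Q_1$.
\end{proposition}

\begin{proof}
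The group $Q_1$ is the image of the second homology of the blow-up of
$X_0$ along $S$. The curves of Proposition~\ref{con:initial}(iii) miss
$Y$, so they are admissible spheres in $X_1$. Choose
$x\in S\cap U_0$ outside the $E_i$. A general flat line of class $\ell$
through $x$ meets $Y$ only at $x$ and is not tangent to $S$. Its strict
transform is an admissible sphere of class $\ell-f$. These classes
generate $Q_1$, so $Q_1\subset\langle\cP_1\rangle$.

Let $I:H_2(X_1)\to\Z^s$ record the intersection numbers with the $H_i$,
and write $\delta_i$ for the standard basis of $\Z^s$. The kernel of $I$
is $Q_1$. It remains to show that $I(a)\in I(\langle\cP_1\rangle)$ for
every spherical class $a$.

Suppose first that an identity with only positive exponents,
\begin{equation}\label{sph:identity}
 \prod_{j=1}^t c_j\gamma_{i_j}c_j^{-1}=1,
\end{equation}
holds in the free group $\pi_1(X_0)$. The loop $\beta_i$ lies in
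$U_0\setminus S$. By Proposition~\ref{con:hopf}(i), there is a
holomorphic disc $\Delta_i$ meeting $H_i$ once and missing the other
Hopf surfaces, whose boundary lies in $U_1$ and represents the conjugacy
class of $\gamma_i$. By \eqref{sph:groups}, the identity
\eqref{sph:identity} holds in $\pi_1(U_1)$. Thus the loops
$\partial\Delta_{i_j}$ bound a sphere with $t$ holes mapped into $U_1$.
Cap it with the discs, and extend their complex structures over the
sphere. The result is an admissible sphere on which $I$ takes the value
$\sum_j\delta_{i_j}$. In particular, $\gamma_i\gamma_{i^*}=1$ gives
\begin{equation}\label{sph:pair}
 \delta_i+\delta_{i^*}\in I(\cP_1).
\end{equation}

Now represent $a$ by a sphere transverse to the $H_i$. Removing small
discs around the intersection points gives an identity in
$\pi_1(X_0)$ among conjugates of the $\gamma_i^{\pm1}$, with exponent
sums $I(a)$. Replace each $\gamma_i^{-1}$ by $\gamma_{i^*}$. This gives
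an identity of the form \eqref{sph:identity}, and each replacement adds
$\delta_i+\delta_{i^*}$ to the exponent sums. By \eqref{sph:pair}, we
conclude that $I(a)\in I(\langle\cP_1\rangle)$.
\end{proof}

\section{The fundamental group and the integral homology}\label{hom:section}

A free factor does not change the second homology of a group. By
\eqref{main:hopf} and Proposition~\ref{sph:generate}, there is therefore
a surjection
\[
 \kappa:H_2(X_1)\longrightarrow H_2(G),\qquad
 \ker\kappa=\langle\cP_1\rangle.
\]

\begin{lemma}\label{hom:kernel}
If $m$ is large enough, there is a subgroup
$K_1\subset\langle\cP_1\rangle$ with $H_2(X_1)/K_1\simeq A$, generated by
$m$ elements $w,a_2,\dots,a_m$ such that $w$ is big and $\ell\in\Z a_2$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{con:big} to $X_1$ and $Q_1$. The classes $w,\ell_0$ lie
in $\ker\kappa$, so $\kappa$ factors through the free group
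$F=H_2(X_1)/\langle w,\ell_0\rangle$ of rank $m+\rk A-b-2$. By the Smith
normal form, $F=F'\oplus F''$, where $\kappa(F'')=0$ and the rank of
$F'$ is the minimal number of generators of $H_2(G)$.

Fix a surjection $A\to H_2(G)$ and lift $\kappa|_{F'}$ to $A$. The rank
of $F''$ tends to infinity with $m$. Hence, for $m$ larger than a bound
depending only on $G$, $A$, and $b$, we can map $F''$ onto the kernel of
$A\to H_2(G)$. Together these maps give a surjection $H_2(X_1)\to A$
which lifts $\kappa$ and kills $w$ and $\ell_0$.

Its kernel $K_1$ lies in $\langle\cP_1\rangle$ and is free of rank $m-b$.
The quotient $K_1/\langle w,\ell_0\rangle$ embeds in $F$, so it is free,
and $w,\ell_0$ extend to a basis of $K_1$. Append $b$ zeros to this basis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:theorem}]
Represent $y_1,\dots,y_m$ by loops in $U_1$, using \eqref{sph:groups}.
Apply Proposition~\ref{con:surgery} to $(X_1,U_1,\ell)$, these loops, and
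$K_1$. Call the result $X$. By Lemma~\ref{main:first}, we have
$\pi_1(X)=G$. The classes $[y_j]$ are linearly independent in $H_1(X_1)$,
so \eqref{con:sequence} gives $H_2(X)\simeq A\oplus\Z f$, where $f$ now
comes from the second blow-up. The assertions about $f$ and $c_1^3$ are
part of Proposition~\ref{con:surgery}.

Each surgery adds two to the Euler characteristic. By
\eqref{main:numbers},
\[
 \chi(X)=8+2k-4n=4-2b_1(G)+2\rk A-2b.
\]
Poincar\'e duality gives
$\chi(X)=2-2b_1(G)+2(\rk A+1)-b_3(X)$. Hence $b_3(X)=2b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:main}]
Take $G=\pi_1(M)$, $A=H_2(M)$, and $2b=b_3(M)$. The hypothesis of
Theorem~\ref{main:theorem} holds by \eqref{main:hopf}. The manifolds $X$
and $M\#\PP^3$ have the same $\pi_1$, $H_2$, and $b_3$. These data
determine all the homology groups, since duality and the universal
coefficient theorem give
\[
 H_3\simeq\Z^{b_3}\oplus\operatorname{Tors}H_2,\qquad
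 H_4\simeq\Z^{b_2}\oplus\operatorname{Tors}H_1,\qquad
 H_5\simeq\Z^{b_1}.\qedhere
\]
\end{proof}

If $H_1(G)$ and $H_2(G)$ are finite, we may take $A=H_2(G)$ and $b=0$.
Choosing $c_1^3\ne0$, we obtain a threefold with fundamental group $G$ and
the rational cohomology ring of $\PP^3$.

\section{Products of odd spheres}\label{ce:section}

Suppose that $H_1(G)=H_2(G)=0$. Let $X$ be given by
Theorem~\ref{main:theorem} with $A=0$, $b=0$, and $d=c_1^3(X)\ne0$. It has
the homology groups of $\PP^3$. Since $c_1(f)=1$, the class $c_1$
generates $H^2(X)$. The Poincar\'e dual $y$ of $f$ generates $H^4(X)$,
and $c_1^2=dy$. We kill both generators by passing to a bundle of Hopf
surfaces over $X$.

\begin{lemma}\label{ce:bundle}
For every large integer $t$, there is a holomorphic vector bundle
$\mathcal V$ of rank two on $X$ with $c_2(\mathcal V)=ty$.
\end{lemma}

\begin{proof}
Let $F_1,F_2,\dots$ be disjoint smooth rational curves of class $f$, and
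let $Z$ be the union of $t$ of them. By adjunction,
$\det N_{F_j}\otimes K_X^{-1}$ is trivial on $F_j$. We use the Serre
construction; see~\cite[Ch.~I, \S5]{OSS}. The local-to-global sequence
for $\Ext$ gives an exact sequence
\[
 \Ext^1(\mathcal I_Z\otimes K_X,\cO_X)\longrightarrow
 H^0(Z,\det N_Z\otimes K_X^{-1})\longrightarrow H^2(X,K_X^{-1}).
\]
An extension whose image in the middle term is nowhere zero is locally
free, and its second Chern class is dual to $Z$. Trivialize the line
bundle on each $F_j$. By naturality in $Z$, the last arrow takes the
form $(\lambda_j)\mapsto\sum\lambda_jo_j$, where $o_j$ depends only on
$F_j$. We need a relation among $t$ of the $o_j$ with all coefficients
nonzero.

The space $H^2(X,K_X^{-1})$ is finite-dimensional. After discarding
finitely many $o_j$, every tail of the sequence spans the same subspace.
Choose two disjoint finite sets of indices, each giving a spanning set
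of that subspace. In any finite set of indices containing both, every
$o_j$ is a combination of the others. A general relation then has all
its coefficients nonzero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:kervaire}]
Each of (ii) and (iii) implies (i) by \eqref{main:hopf}. The threefold
$X$ shows that (i) implies (ii).

To obtain (iii), choose $\mathcal V$ as in Lemma~\ref{ce:bundle} with $t$
prime to $d$. Following Calabi and Eckmann~\cite{CE}, remove the zero
sections from $K_X$ and $\mathcal V$, and let $\zeta\in\CC$ act on their
fiber product by the scalars $(e^\zeta,e^{i\zeta})$. The action is free
and proper, and every orbit meets the fiber product of the unit sphere
bundles exactly once. The quotient $\widehat X$ is thus a compact complex
fivefold. It is an $S^3$-bundle over the unit circle bundle $R$ of $K_X$.

The Euler class of $R$ has value $-1$ on the spherical class $f$. Hence
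$\pi_1(\widehat X)=\pi_1(R)=G$. The Gysin sequence shows that the only
nonzero cohomology group of $R$ in degrees $1,\dots,6$ is
$H^4(R)=\Z/d$, generated by $y$. The Euler class of $\widehat X\to R$
is $ty$, which is also a generator. A second Gysin sequence gives
\[
 H^3(\widehat X)\simeq\Z,\qquad
 H^i(\widehat X)=0\quad(i=1,2,4,5,6).
\]
By the universal coefficient theorem and Poincar\'e duality,
$\widehat X$ has the integral homology of $S^3\times S^7$.
\end{proof}

\appendix
\section{Curves in a marked threefold}\label{app:curves}

Let $x\in U$, and identify a tube around a flat line of class $\ell$
through $x$ with $T_1\subset\PP^3$. Choose three noncoplanar lines through
$x$ inside $T_1$, and affine coordinates $w=(w_1,w_2,w_3)$ in which they
are the axes. After rescaling, $T_1$ contains the closure of
\[
 \Xi=\{w\in\CC^3:\text{ at least two of }|w_1|,|w_2|,|w_3|
 \text{ are at most }1\},
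\]
and $U$ contains the polydisc $B_x=\{\max_k|w_k|<1/2\}$.

Suppose that $f=(f_1,f_2,f_3)$ is a triple of meromorphic functions on a
Riemann surface and that
\begin{equation}\label{app:cross}
 |f_k|<1\text{ outside }A_k,\qquad
 A_1,A_2,A_3\text{ pairwise disjoint closed sets}.
\end{equation}
Then $f$ defines a holomorphic map to $\overline\Xi$, and hence to $X$.
The plane at infinity pulls back to the sum of the polar divisors of
the $f_k$. No bound on $f_k$ inside $A_k$ is needed.

We also use a standard general position argument; compare
\cite[Ch.~II, \S3]{Kollar}.

\begin{lemma}\label{app:general}
Let $v:C\to X$ be a holomorphic map from a compact Riemann surface. Let
$Z\subset C$ be a finite set on which $v$ is injective and $dv\ne0$.
Suppose that $H^1(C,v^*TX(-2Z-D))=0$ for all effective divisors $D$ of
degree two. For every curve $Y\subset X$, the map $v$ is a uniform limit
of holomorphic embeddings $v'$ which have the same one-jets on $Z$,
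satisfy the same vanishing, and map $C\setminus Z$ into $X\setminus Y$.
\end{lemma}

\begin{proof}
The hypothesis implies $H^1(C,v^*TX(-2Z))=0$. Hence the maps near $v$ with
the given jets form a complex manifold $\mathcal H$. The hypothesis
persists near $v$ by semicontinuity. It shows that evaluation at two
distinct points of $C\setminus Z$, and evaluation of the one-jet at one
such point, are submersions on $\mathcal H$. The conditions
\[
 v'(p)=v'(q),\qquad dv'(p)=0,\qquad v'(p)\in Y\cup v(Z)
\]
thus have codimension at least $3,3,2$, while the points vary in
dimension $2,1,1$. The maps satisfying one of them form a set of
measure zero.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{con:rational}]
Take $B=B_{x_0}$. For each given point, choose a closed disc
$\Delta_j\subset\CC$ with center $z_j$, and an affine embedding
$\Delta_j\to B$ with the required value and tangent at $z_j$. Take the
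discs disjoint. In each, choose three disjoint closed annuli $A_{jk}$
centered at $z_j$, and put $A_k=\bigcup_jA_{jk}$.

Define $F_k$ on $\PP^1\setminus\operatorname{int}A_k$ to be the $k$th
coordinate of the affine map on each disc enclosed by an $A_{jk}$, and
zero elsewhere. Runge's theorem with interpolation gives a rational
function $f_k$, with poles in $\operatorname{int}A_k$, which is close to
$F_k$ on its domain and has the same one-jets at the $z_j$. Thus
\eqref{app:cross} holds. We can make the number $N$ of poles as large as
we like, by adding to $f_1$ a small multiple of
$(z-p)^{-\mu}\prod_j(z-z_j)^2$ with $p\in\operatorname{int}A_1$ and $\mu$
large.

We obtain a map $v:\PP^1\to T_1$ of degree $N$. By the Euler sequence,
$v^*TX$ is a quotient of $\cO(N)^{\oplus4}$. For large $N$,
Lemma~\ref{app:general} applies with $Z=\{z_j\}$.
\end{proof}

The next proof uses Mergelyan's theorem for manifold-valued maps
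\cite[Theorem~1.4]{Forstneric}, in the following form. Let $\Gamma$ be a
compact subset of an open Riemann surface whose complement has finitely
many components. Then every continuous map from $\Gamma$ to a complex
manifold, holomorphic in the interior of $\Gamma$, is a uniform limit of
maps holomorphic near $\Gamma$.

\begin{proof}[Proof of Proposition~\ref{con:elliptic}]
Take an admissible sphere of class $a$. After a homotopy inside $U$, it
is constant with value $x_0$ on a small disc. Attach a handle in this
disc, and map it onto $\gamma$. Extend the complex structure from the
complement of the disc over the resulting torus $C$. We obtain an
admissible map $u:C\to X$ of class $a$, and a smooth nonseparating simple
closed curve $\beta\subset C$ on which $u$ traces out $\gamma$.

For every large $N$, we construct a holomorphic map $v:C\to X$ of class
$a+N\ell$, as close to $u$ on $\beta$ as required for (iii), such that
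\begin{equation}\label{app:vanishing}
 H^1(C,v^*TX(-D))=0\qquad\text{whenever }\deg D\leq2.
\end{equation}
Lemma~\ref{app:general}, with $Z=\emptyset$, then gives the curve $E$.
Property (ii) follows because $N_E$ is a quotient of $TX|_E$.

\emph{Reduction to discs.}
Choose a compact, smoothly bounded neighborhood $C'$ of
$u^{-1}(X\setminus U)$, disjoint from $\beta$, near which $u$ is
holomorphic. Triangulate the closure of $C\setminus C'$, with $\beta$
in the one-skeleton, so finely that each closed triangle is mapped into
some polydisc $B_j=B_{x_j}$. Write $w^j$ for its coordinates. Let $\Gamma$
be the union of $C'$ and the one-skeleton. By Mergelyan's theorem, there
is a map $u_0$, holomorphic near $\Gamma$, which is close to $u$ on a
neighborhood of $\Gamma$.

Identify the $j$th open triangle with the unit disc by a holomorphic
coordinate $z_j$. Choose $\rho_1<\rho_2<\rho_3<1$ so that this
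neighborhood contains the sets $\{|z_j|\geq\rho_1\}$ and $u_0$ maps
them into $B_j$. Put
\[
 \Omega=C\setminus\bigcup_j\{|z_j|\leq\rho_2\},\qquad
 \Delta_j=\{|z_j|<\rho_3\},\qquad R_j=\Omega\cap\Delta_j.
\]
Since $B_j$ is convex, any continuous extension of $u_0|_\Omega$ mapping
each $\Delta_j$ into $B_j$ is homotopic to $u$. Choose disjoint closed
concentric annuli $A_{j1},A_{j2},A_{j3}$ in $\{\rho_1<|z_j|<\rho_2\}$, and
points $p_k\in\operatorname{int}A_{1k}$.

\emph{The gluing equation.}
The graph of $u_0$ over a neighborhood of $\overline\Omega$ has a Stein
neighborhood~\cite{Siu}, and $u_0^*TX$ is trivial there. Extend a frame to
three vector fields tangent to the factor $X$, and compose their flows.
This gives a holomorphic map $e(z,t)\in X$, defined for $z$ near
$\overline\Omega$ and small $t\in\CC^3$, with $e(z,0)=u_0(z)$ and
$\partial_te$ invertible.

Write $H^\infty$ for bounded holomorphic functions. For an integer $\mu$,
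let $\mathcal S$ be the finite-dimensional space of triples on $\Delta_1$
whose $k$th entry is a principal part at $p_k$ of order at most $\mu$.
We regard $\sigma\in\mathcal S$ as zero on the other discs. Define a
holomorphic map of Banach spaces, near the origin, by
\[
 \begin{gathered}
 \Phi:H^\infty(\Omega)^3\oplus\bigoplus_jH^\infty(\Delta_j)^3
 \oplus\mathcal S\longrightarrow\bigoplus_jH^\infty(R_j)^3,\\
 \Phi(t,g,\sigma)_j(z)=w^j\bigl(e(z,t(z))\bigr)-g_j(z)-\sigma(z).
 \end{gathered}
\]
Let $\cE_t$ be the bundle on $C$ obtained from the trivial bundles on
$\Omega$ and the $\Delta_j$ using the transition matrices
$\partial_t(w^j\circ e)(z,t(z))$. Let $\cE_t'\supset\cE_t$ be the bundle
whose sections may have a pole of order at most $\mu$ at $p_k$ in the
$k$th entry. The derivative of $\Phi$ at $(t,g,\sigma)$ is the \v Cech
coboundary of $\cE_t'$ for this Stein cover, restricted to bounded
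cochains.

If a bounded cocycle is the coboundary of $(\dot t,\dot g,\dot\sigma)$,
then $\dot t$ and $\dot g$ are automatically bounded. Indeed, near each
boundary circle of $R_j$, one of them is holomorphic across that circle,
and the equation bounds the other.

By Serre duality, $H^1(\cE_0')$ is dual to the space of sections of
$K_C\otimes\cE_0^*$ whose $k$th entry vanishes to order $\mu$ at $p_k$ for
each $k$. Fix $\mu$ so large that this space is zero. Then $d\Phi(0)$ is
surjective with finite-dimensional kernel. By the implicit function
theorem, $\Phi$ maps every neighborhood of $0$ onto a neighborhood of
$\Phi(0)$.

The derivative remains surjective near $0$. Every class in $H^1(\cE_t')$
has a bounded cocycle, since the same duality argument represents it by
principal parts of some order at the $p_k$. Thus $H^1(\cE_t')=0$ for
small $t$. With $D_0=\mu(p_1+p_2+p_3)$, it follows that
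\begin{equation}\label{app:uniform}
 H^1(C,\cE_t(D_0))=0\qquad\text{for all small }t.
\end{equation}

\emph{Solving the equation.}
On $\overline\Delta_j\setminus\operatorname{int}A_{jk}$, define $F_{jk}$ to
be $w^j_k\circ u_0$ on the outer component and zero on the inner one.
Then $|F_{jk}|<1/2$, and the $F_{jk}$ restrict to $\Phi(0)$ on the $R_j$.
By Runge's theorem, $F_{jk}$ is uniformly approximated by rational
functions $r_{jk}$ whose poles in $\overline\Delta_j$ lie in
$\operatorname{int}A_{jk}$. Adding small terms, we arrange that $r_{1k}$
has a pole of order greater than $\mu$ at $p_k$. Adding further simple
poles with small residues, we can make the total number of poles in the
discs equal to any sufficiently large $N$, while keeping the error below
a fixed tolerance.

For a small enough tolerance, there is a small solution of
$\Phi(t,g,\sigma)=r$. The triple $f_j=r_j+g_j+\sigma$ on $\Delta_j$
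satisfies \eqref{app:cross}, and has the same polar divisors as $r_j$.
On $R_j$, it agrees with $w^j(e(z,t(z)))$. These maps glue to a holomorphic
map $v:C\to X$, which is close to $u$ on $\beta$.

Compare $v|_{\Delta_j}$ with a disc in $B_j$ having the same boundary. Their
difference is a sphere in a tube $T_1$, whose intersection number with the
plane at infinity is the number of poles of $f_j$. Since $H_2(T_1)$ is
generated by a line, $v$ has class $a+N\ell$.

Finally, let $D_\infty$ be the sum of all the polar divisors; it has
degree $N$. The vector fields $\partial/\partial w_k$ on $\PP^3$ vanish
along the plane at infinity. Hence $\cE_t(D_\infty)$ is a subsheaf of
$v^*TX$ of full rank. If $N\geq\deg D_0+3$ and $\deg D\leq2$, then
$D_\infty-D-D_0$ is linearly equivalent to an effective divisor on the
elliptic curve $C$. So $\cE_t(D_0)$ embeds in $v^*TX(-D)$ with torsion
quotient, and \eqref{app:uniform} gives \eqref{app:vanishing}.
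\end{proof}

\section{The Hopf transformation}\label{app:hopf}

We follow the method of~\cite[Section~4]{Viaclovsky}: first transform the
normal bundle, and then extend the complex structure of $W$ across the
new divisor.

\begin{proof}[Proof of Proposition~\ref{con:hopf}]
Write $E=\CC/\Lambda$, where $\Lambda=\Z+\tau\Z$, $\operatorname{Im}\tau>0$,
and $1\in\Lambda$ is the class of $\beta$. The normal bundle $N_E$ is the
quotient of $\CC\times\CC^2$ by
\[
 \lambda\cdot(z,u_1,u_2)
 =(z+\lambda,\chi_1(\lambda)u_1,\chi_2(\lambda)u_2),
 \qquad\lambda\in\Lambda,
\]
for unitary characters $\chi_j$. Choose $10\leq a_j<11$ with
$e^{2\pi ia_j}=\chi_j(1)$, and put
\[
 h=e^{2\pi iz},\qquad v_j=h^{-a_j}u_j,\qquad
 \text{where }h^{a_j}=e^{2\pi ia_jz}.
\]
These functions are invariant under $1\in\Lambda$. The element $\tau$ acts by
\[
 h\longmapsto e^{2\pi i\tau}h,\qquad
 v_j\longmapsto\chi_j(\tau)e^{-2\pi ia_j\tau}v_j,
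\]
and expands both $v_j$. Hence
\[
 \widehat N=\bigl(\CC\times(\CC^2\setminus\{0\})\bigr)/\langle\tau\rangle
\]
is a complex manifold. The divisor $H=\{h=0\}$ is a Hopf surface, and
$\widehat N\setminus H=N_E\setminus E$. The function
$|u|^2=\sum_j|h|^{2a_j}|v_j|^2$ extends to a continuous proper function on
$\widehat N$ which vanishes exactly on $H$.

Identify a neighborhood of $E$ in $W$ with $\{|u|<\epsilon\}\subset N_E$
by a smooth tubular neighborhood map. Replace it by
$\{|u|<\epsilon\}\subset\widehat N$. This gives a closed smooth manifold
$W'$. We must extend the complex structure $J$ of $W\setminus E$
across $H$.

Near each point of $E$, there are $J$-holomorphic coordinates of the form
\[
 Z=z+F_0,\qquad U_j=u_j+F_j\quad(j=1,2),
\]
where $F_0$ is smooth and vanishes on $E$, and $F_1,F_2$ are smooth and
vanish to second order on $E$. Take finitely many such charts and
transport them by $\Lambda$. Since $\Lambda$ acts by translations and
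rotations, the bounds on their derivatives are uniform in $z\in\CC$.
The $(1,0)$-forms of $J$ are spanned by
\begin{align*}
 2\pi ih\,dZ&=dh+2\pi ih\,dF_0,\\
 h^{-a_j}(dU_j-2\pi ia_ju_j\,dZ)
 &=dv_j+h^{-a_j}dF_j-2\pi ia_jv_j\,dF_0.
\end{align*}
Let $v$ range over a compact set. In the coordinates $(h,v)$, the
derivatives of order $\nu$ of $F_0$ are $O(|h|^{10-\nu})$, and those of
$F_1,F_2$ are $O(|h|^{20-\nu})$. The displayed forms thus differ from
$dh,dv_1,dv_2$ by terms whose derivatives of order $\nu$ are
$O(|h|^{8-\nu})$. Therefore $J$ extends to an almost complex structure of
class $C^7$ on $W'$, agreeing along $H$ with that of $\widehat N$. Its
Nijenhuis tensor vanishes by continuity. By the Newlander--Nirenberg
theorem~\cite{NN}, $W'$ is a complex manifold, and $H$ is a complex
submanifold.

Take a small holomorphic disc transverse to $H$. The function $h$ is an
orientation-preserving $C^1$ coordinate on it. The lifts of $\beta$ to
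$\CC/\Z=\CC^*$ are Jordan curves winding once positively around $h=0$, and
they shrink to zero under powers of $\tau$. A small lift bounds a subdisc.
Its boundary projects to $\beta$ in the tubular neighborhood, and $|u|$
is arbitrarily small on it. This proves (i).

The torus in (ii) projects to $E$ by a map which sends the meridian of $H$
to $1\in\Lambda$ and a second generator to $\tau$ modulo $\Z$. This map has
degree $\pm1$, which proves (ii).
\end{proof}

\end{document}
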